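\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\ls}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\nn}{\mathfrak n}

\begin{document}

\title[Large data scattering around a self-similar vortex]{Large data scattering for 1D cubic NLS\\ around a self-similar vortex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The self-similar solutions of the binormal flow correspond to the constant solutions of a 1D cubic NLS equation with coefficient $1/t$. Banica and Vega proved that small $L^2$ perturbations of these constants scatter, under a condition on the low frequencies. We remove both the smallness and the square integrability. For either sign of the nonlinearity and any $1<p\le2$, every perturbation with Fourier transform in $L^p+L^2$ generates a global solution that scatters, and the wave operators are bijective. We determine exactly when the convergence to a free evolution holds with no loss in the exponent. The lower bound on $p$ is optimal: for $p=1$ scattering fails for arbitrarily small data.
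\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The binormal flow $\chi_t=\chi_x\wedge\chi_{xx}$ is the classical approximate law of motion of a vortex filament. For each $a>0$ it has a self-similar solution, with curvature $a/\sqrt t$ and torsion $x/2t$, which is smooth for $t>0$ and has a corner at $t=0$ \cite{GRV}. The Hasimoto transform \cite{Ha} sends it to $\psi_a=ae^{ix^2/4t}/\sqrt t$. After a normalization of constants, the stability of this singularity becomes a question on the behavior at $t=0$ of perturbations of $\psi_a$ in
\begin{equation}\label{psi}
i\psi_t+\psi_{xx}+\sigma\Big(|\psi|^2-\frac{a^2}t\Big)\psi=0 .
\end{equation}
Vortex filaments correspond to $\sigma=1$, and the flow in Minkowski space to $\sigma=-1$. We treat both signs, and we put $\nu=\sigma a^2$.

The pseudo-conformal transformation $\psi(t,x)=t^{-1/2}e^{ix^2/4t}\,\overline v(1/t,x/t)$ sends $t=0$ to $t=\infty$, the function $\psi_a$ to the constant $a$, and \eqref{psi} to
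\begin{equation}\label{v}
iv_t+v_{xx}+\frac\sigma t(|v|^2-a^2)v=0 .
\end{equation}
The perturbation $w=v-a$ solves
\begin{equation}\label{w}
iw_t+w_{xx}+\frac\nu t(w+\overline w)=\frac{F(w)}t,\qquad F(w)=-\sigma\big(aw^2+2a|w|^2+|w|^2w\big).
\end{equation}
We denote by $S(t,\tau)$ the real-linear propagator of \eqref{w} with $F=0$. The function to be compared with a free evolution is $u=e^{-i\nu\log t}w$.

Banica and Vega constructed modified wave operators for \eqref{w} in \cite{BV1}, and proved asymptotic completeness for small data in \cite{BV2}. Let $X^\gamma$ be the space of $f$ with $\hat f\in L^2(|\xi|>1)$ and $|\xi|^{2\gamma}\hat f\in L^\infty(|\xi|\le1)$. Theorem 1.1 of \cite{BV2} states that if $0\le\gamma<\frac14$ and $u(1)$ is small in $X^\gamma$ with respect to $a$, then the solution is global and there is $f_+\in L^2$ such that, for all small $\delta>0$,
\begin{equation}\label{BV}
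\|u(t)-e^{it\partial_x^2}f_+\|_{L^2}\ls t^{-\frac14+\gamma+\delta},\qquad |\hat f_+(\xi)|\ls|\xi|^{-2(\gamma+\delta)}\quad(|\xi|\le1).
\end{equation}
The geometric consequences were developed in \cite{BV3,BV4}; see also \cite{Gu1}. Solutions that approach other self-similar solutions, or sums of Dirac masses, were constructed in \cite{GV,Gu2}, and asymptotic completeness in the periodic setting was obtained in \cite{BLTV}. We refer to \cite{BV5,DMV} for surveys. In these works, completeness around the constant on the line is limited to small square integrable perturbations.

Neither restriction is needed. For $1\le p\le2$ let
$$\X^p=\{f:\hat f\in L^p+L^2\},\qquad \theta=\frac12\Big(1-\frac1p\Big),\qquad \ell(t)=1+|\log t| .$$
These spaces increase as $p$ decreases, and $\X^2=L^2$. For $p<2$ they contain functions of infinite mass, whose Fourier transform may fail to be in $L^2$ near every frequency. Solutions are understood in the spaces $Z^p(I)\subset C(I,\X^p)\cap L^4(I,L^\infty)$ of \S\ref{ss-local}, for compact intervals $I$. Our main result is the following.

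\begin{theorem}\label{main}
Let $a>0$, $\sigma=\pm1$ and $1<p\le2$. For every $w(1)=u(1)\in\X^p$, equation \eqref{w} has a unique solution on $(0,\infty)$. It has the following properties, where $t\ge1$ and the constants depend on the datum.
\begin{itemize}
\item[(i)] There is a unique $g\in\X^p$ such that
$$\|w(t)-S(t,1)g\|_{\X^p}\le C\,t^{-\theta}\ell(t)^2 .$$
The map $w(1)\mapsto g$ is a bijection of $\X^p$.
\item[(ii)] There is $f_+$ such that for every $1\le r<p$
$$\|u(t)-e^{it\partial_x^2}f_+\|_{\X^r}\le C_r\,t^{-\frac12(\frac1r-\frac1p)}\ell(t)^2 .$$
The map $u(1)\mapsto f_+$ is a bijection of $\bigcup_{1<p\le2}\X^p$.
\item[(iii)] The convergence $e^{-it\partial_x^2}u(t)\to f_+$ holds in $\X^p$ itself if and only if
\begin{equation}\label{logcond}
\log|\xi|\ \widehat{\Re u}(1,\xi)\in L^p(-1,1).
\end{equation}
\end{itemize}
\end{theorem}

If $2\gamma p<1$, the elements of $X^\gamma$ belong to $\X^p$ and satisfy \eqref{logcond}. So Theorem \ref{main} gives scattering for all data in $X^\gamma$ in the range $0\le\gamma<\frac12$. In the range of \cite{BV2} we recover \eqref{BV} with no smallness, and with logarithms in place of the losses in $\delta$.

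\begin{corollary}\label{cor}
Let $0\le\gamma<\frac14$ and $u(1)\in X^\gamma$. Then for $t\ge1$ and almost all $|\xi|\le1$,
$$\|u(t)-e^{it\partial_x^2}f_+\|_{L^2}\le Ct^{-\frac14}\big(t^\gamma\ell(t)+\ell(t)^2\big),\qquad
|\hat f_+(\xi)|\le C\big(|\xi|^{-2\gamma}\ell(|\xi|)+\ell(|\xi|)^2\big).$$
\end{corollary}

The endpoints $p=1$ and $\gamma=\frac12$ cannot be reached.

\begin{theorem}\label{fail}
For all $a,\epsilon>0$ and $\sigma=\pm1$ there is a datum with $\hat w(1)$ supported in $[-1,1]$ and $\|\hat w(1)\|_{L^1}+\|\xi\hat w(1)\|_{L^\infty}<\epsilon$, whose solution exists for all $t\ge1$, and for which the measure of $\{x:|w(t,x)|\ge a\}$ is unbounded as $t\to\infty$. In particular $e^{-it\partial_x^2}u(t)$ has no limit in $\X^1$.
\end{theorem}

\begin{remark}
The pseudo-conformal image of $e^{it\partial_x^2}f$ is the free evolution of a constant multiple of $\overline{\hat f}(\cdot/2)$, and $\psi_a$ is the free evolution of a Dirac mass. So Theorem \ref{main} says that the Dirac mass is asymptotically stable under all $L^p$ perturbations, $1<p\le2$. If $\psi(1)=\psi_a(1)+e^{i\partial_x^2}\psi_1$ with $\psi_1\in L^p+L^2$, the solution of \eqref{psi} exists on $(0,1]$, and $e^{-i\nu\log t}e^{-it\partial_x^2}(\psi-\psi_a)(t)$ converges in $L^r+L^2$ as $t\to0$, for all $1\le r<p$. We do not pursue the consequences for the binormal flow here.
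\end{remark}

Let us describe the proof. We write the datum as a small function with Fourier transform in $L^1\cap L^p$, plus a large function in $L^2$. The small part generates a global solution $w^\circ$, and we compare $w$ with $w^\circ$ through a conserved transition matrix. We show that the two transition matrices differ by a function in $L^2$. We then show that this forces $w-w^\circ$ to be a solution of the linearized equation, up to an error $O(t^{-1/2})$ in $L^\infty$. This last step uses a Riemann--Hilbert problem normalized by the data of $w^\circ$, so that no information on the solitons of $w$ is required. Once $w$ is known to decay, scattering follows by perturbation.

Several tools come from earlier work. The ordinary differential system of \S\ref{s-lin} is that of \cite{BV2}. Splitting of data and Fourier--Lebesgue spaces were used for the cubic NLS in \cite{VV,Gr}, and the spaces $Z^p$ are modelled on those of \cite{Zy}. The Lax pair is the pseudo-conformal image of the one in \cite{ZS}, and for $v=a$ it is the parabolic cylinder model of \cite{Its,DZ}. Lemma \ref{planch} is a local form of the nonlinear Plancherel identity \cite{TT}; it uses a large imaginary spectral parameter, as in \cite{KVZ,KT}. We also use squared eigenfunctions \cite{Ka} and a quantitative form of the argument behind the vanishing lemma \cite{Zx}.

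Section \ref{s-lin} deals with the linear equation and Section \ref{s-small} with small solutions. The estimates for large solutions occupy Section \ref{s-large}. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{s-scat}, except for the bijectivity statements, which are in Appendix \ref{a-wave}. Theorem \ref{fail} is proved in Appendix \ref{a-fail}.

We normalize the Fourier transform by $f=\int e^{ix\xi}\hat f\,d\xi$, so that $\A=\{f:\hat f\in L^1\}$ is a Banach algebra. We write
$$I_T=[T,2T],\qquad\omega(\rho)=1+\log_+(1/\rho),\qquad\Pi(t)=e^{-i\nu\log t}e^{-it\partial_x^2}.$$
Sums over $T$ are dyadic, and matrices carry the Hilbert--Schmidt norm. Implicit constants may always depend on $a$ and on the exponents.

\section{Scattering for the linear equation}\label{s-lin}

We call multiplier an operator that acts by a matrix on $(\widehat{\Re f}(\xi),\widehat{\Im f}(\xi))$. Let
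$$f^\sharp(\xi)=|\widehat{\Re f}(\xi)|+|\widehat{\Im f}(\xi)|\approx|\hat f(\xi)|+|\hat f(-\xi)|,\qquad f^\flat_\tau=f^\sharp+\omega(\tau\xi^2)|\widehat{\Re f}| .$$

\begin{lemma}\label{lin}
For all $t,\tau>0$ we have $(S(t,\tau)f)^\sharp\ls\ell(t/\tau)f^\sharp$. There is a multiplier $\Omega$, with $(\Omega^{-1}f)^\sharp\ls\omega(\xi^2)f^\sharp$, such that $\Omega_\tau=\Omega S(1,\tau)$ satisfies, for $1\le\tau\le t$,
\begin{equation}\label{linrate}
f^\sharp+(\Omega_\tau f)^\sharp\approx f^\flat_\tau,\qquad\big(\Pi(t)S(t,\tau)f-\Omega_\tau f\big)^\sharp\ls\frac{f^\flat_\tau}{1+t\xi^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $y$ be a linear solution. As functions of $\rho=t\xi^2$, the modes $Y=\widehat{\Re y}$ and $Z=\widehat{\Im y}$ solve
$$Y'=Z,\qquad Z'=(2\nu/\rho-1)Y.$$
The propagator has determinant one, so it has the same norm as its inverse. Thus we only need to work forward in time.

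For $\rho\le1$ let $L(\rho)=\left(\begin{smallmatrix}1&0\\2\nu\log\rho&1\end{smallmatrix}\right)$. The vector $L^{-1}(Y,Z)$ solves a system with coefficients $O(\omega(\rho)^2)$, which are integrable at $0$. So there is a fundamental matrix $B(\rho)L(\rho)$ with $\det B=1$ and $B=I+O(\rho\,\omega(\rho)^4)$. For $\rho_0\le\rho\le1$ the propagator is therefore
$$B(\rho)L(\rho/\rho_0)B(\rho_0)^{-1}=B(\rho)\big(L(\rho/\rho_0)+O(1)\big).$$

For $\rho\ge1$ the functions $c_\pm=e^{\pm i(\rho-\nu\log\rho)}(Y\pm iZ)$ solve
$$c_\pm'=\pm\frac{i\nu}\rho e^{\pm2i(\rho-\nu\log\rho)}c_\mp .$$
The coefficient is the derivative of a function of size $O(1/\rho)$, up to an error $O(\rho^{-2})$. Hence $c=(c_+,c_-)$ has a limit, $|c(\rho)|\approx|c(\infty)|$, and $|c(\rho)-c(\infty)|\ls|c(\infty)|/\rho$.

The Fourier transform of $\Pi(t)y(t)$ is $|\xi|^{2i\nu}c_+(t\xi^2)$. We define $\Omega y(1)$ as the function with Fourier transform $|\xi|^{2i\nu}c_+(\infty)$. All the assertions follow by composing the propagators of the two regions.
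\end{proof}

H\"older's inequality on $|\xi|\le1$ now gives, for $1\le r<p\le2$ and $1\le\tau\le t$,
\begin{equation}\label{holder}
\begin{gathered}
\|S(t,\tau)f\|_{\X^r}+\|\Omega^{\pm1}f\|_{\X^r}\ls\|f\|_{\X^p},\\
\|\Pi(t)S(t,1)f-\Omega f\|_{\X^r}\ls t^{-\frac12(\frac1r-\frac1p)}\ell(t)\|f\|_{\X^p}.
\end{gathered}
\end{equation}

\section{Small solutions of the nonlinear equation}\label{s-small}

\subsection{Local theory}\label{ss-local}
Let $Z^p(I)$ be the space of $y$ such that $e^{-it\partial_x^2}y\in W^{1,1}(I,\X^p)$, with norm
$$\|y\|_{Z^p(I)}=\|y\|_{L^\infty(I,\X^p)}+\|iy_t+y_{xx}\|_{L^1(I,\X^p)}.$$

\begin{lemma}\label{multi}
Let $1\le p\le2$, $k\in\{2,3\}$ and $d=|I|^{-1/4}+|I|^{-\theta}$. Then
$$\|y\|_{L^4(I,L^\infty)}\ls|I|^{\frac14}d\,\|y\|_{Z^p(I)},\qquad\|y_1\cdots y_k\|_{L^1(I,\X^p)}\ls|I|\,d^{k-1}\prod_j\|y_j\|_{Z^p(I)}.$$
Any factor may be replaced by its conjugate.
\end{lemma}

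\begin{proof}
By Duhamel's formula and Minkowski's inequality we may take $y_j=e^{it\partial_x^2}f_j$, with each $\hat f_j$ in $L^p$ or in $L^2$.

If all $f_j\in\A$, then $\|y_j\|_{L^4L^\infty}\le|I|^{1/4}\|f_j\|_\A$, and the product is bounded in $L^1(I,\A)$ by $|I|\prod\|f_j\|_\A$. If all $f_j\in L^2$, the Strichartz estimate gives $\|y_j\|_{L^4L^\infty}\ls\|f_j\|_{L^2}$, and the product is bounded in $L^1(I,L^2)$ by $C|I|^{1-(k-1)/4}\prod\|f_j\|_{L^2}$. Multilinear complex interpolation, with parameter $4\theta$, gives both estimates when all $\hat f_j\in L^p$. If some $f_j$ is in $L^2$, we put that factor in $L^\infty L^2$ and the others in $L^4L^\infty$.
\end{proof}

By contraction, \eqref{w} is locally well posed in $Z^p$ for $1\le p\le2$. The dependence on the datum is Lipschitz, and the lifespan is uniform for bounded data and for initial times in a compact subset of $(0,\infty)$. By the usual energy estimates, a Schwartz datum gives a solution that is smooth in time with values in the Schwartz class, and this solution continues as long as its $L^2_tL^\infty_x$ norm is finite.

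For $p>1$, $T\ge1$ and $I\subset I_T$, Lemma \ref{multi} gives
\begin{equation}\label{Fest}
\int_I\|F(w)\|_{\X^p}\frac{dt}t\ls T^{-\theta}\|w\|_{Z^p(I)}^2+T^{-2\theta}\|w\|_{Z^p(I)}^3,
\end{equation}
and the corresponding estimate for differences. A continuity argument for large $T$, and the local theory for bounded $T$, show that
\begin{equation}\label{upgrade}
\sup_{t\ge1}\frac{\|w(t)\|_{\X^p}}{\ell(t)}<\infty\quad\Longrightarrow\quad\sup_{T\ge1}\frac{\|w\|_{Z^p(I_T)}}{\ell(T)}<\infty .
\end{equation}
The same holds with $\ell$ replaced by $1$.

\subsection{Global solutions}
Until the end of Section \ref{s-large} we fix $1<p<2$ and $0<t_*\le1$, and constants may depend on $t_*$. We call \emph{reference solution} a solution $w^\circ$ of \eqref{w} whose datum is a Schwartz function with $\|\hat w^\circ(1)\|_{L^1\cap L^p}\le\epsilon$. Here $\epsilon$ is small in terms of $a,p,t_*$. We put $v^\circ=a+w^\circ$. The linearized equation around $v^\circ$ is
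\begin{equation}\label{linearized}
iy_t+y_{xx}+\frac\sigma t\big((2|v^\circ|^2-a^2)y+(v^\circ)^2\,\overline y\big)=0 .
\end{equation}

\begin{prop}\label{small}
A reference solution exists on $[t_*,\infty)$. For $T,t\ge t_*$, and for the solutions $y$ of \eqref{linearized} with data in $\X^p$,
$$\|w^\circ\|_{Z^p(I_T)}\ls\epsilon\,\ell(T),\qquad\|y\|_{Z^p(I_T)}\ls\ell(T)\|y(1)\|_{\X^p},\qquad\|w^\circ(t)\|_\A\ls\epsilon .$$
\end{prop}

\begin{proof}
On $[t_*,1]$ the estimates follow from the local theory in $\X^p$ and in $\A$. For $t\ge1$ we write $w$ for $w^\circ$ and use
\begin{equation}\label{duh}
w(t)=S(t,1)w(1)-\int_1^tS(t,\tau)\,iF(w(\tau))\frac{d\tau}\tau .
\end{equation}
By Lemma \ref{lin} and \eqref{Fest}, the quantity $\sup_T\|w\|_{Z^p(I_T\cap[1,t_1])}/\ell(T)$ is bounded by $C\epsilon$ plus a constant times its square and its cube, uniformly in $t_1$. This gives the first estimate by continuity. The second follows in the same way, since the source term for $y$ is $F'(w)y/t$.

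By \eqref{duh} and \eqref{holder} we have $\|w(t)\|_{\X^1}\ls\epsilon$. So for the third estimate only the frequencies $|\xi|\ge1$ remain. Suppose that $b=\sup_{[1,t_1]}\|w(t)\|_\A\le1$. The profile $f=\Pi(t)w$ solves
$$f_t=\frac it\,\Pi(t)\big(\nu\overline w-F(w)\big).$$
On an interval $I\subset I_T\cap[1,t_1]$, its supremum and its total variation are $O(b)$ in $\A$, and $O(\epsilon\ell(T))$ in $\X^p$.

We estimate the increment of $\hat f$ over $I$ in $L^1(|\xi|\ge1)$. In each factor on the right we write $f(t)$ as its initial value plus the integral of $f_t$. This reduces the matter to time-independent profiles $f_j$, multiplied by integrals
$$\int_Je^{it\Theta}t^{-1+ic}\,dt=O\big(\min(1,(T|\Theta|)^{-1})\big),\qquad J\subset I,$$
where $c$ is a real constant. For $\overline w$ the phase is $\Theta=2\xi^2\ge2$. For $w^2$, $|w|^2$ and $|w|^2w$ it is, respectively,
$$2\xi_1\xi_2,\qquad-2(\xi_1-\xi_2)\xi_2,\qquad2(\xi_1-\xi_2)(\xi_3-\xi_2).$$
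Either $|\Theta|\ge T^{-1/2}$, or one of the two linear factors is at most $T^{-1/4}$. In the second case one variable $\xi_j$ is confined, given the others, to an interval of length $2T^{-1/4}$. On this interval the integral of $|\hat f_j|$ is $O(T^{-\theta/2}\|f_j\|_{\X^p})$.

So the increment is $O(T^{-1/2}b+T^{-\theta/2}\epsilon\ell(T))$. We sum over $T\ge T_0$, and use Gronwall's inequality in $\A$ on $[1,T_0]$. This gives $b\le C(T_0)\epsilon+CT_0^{-1/2}b$. Choosing $T_0$ large and then $\epsilon$ small closes the argument.
\end{proof}

\section{A-priori controls for large solutions}\label{s-large}

In this section $w$ is a Schwartz solution of \eqref{w} and $v=a+w$. Objects attached to a reference solution carry the superscript $\circ$. Those attached to $v=a$ carry the subscript $0$.

\subsection{The transition matrix}
Let
$$\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad[f]=\begin{pmatrix}0&f\\-\sigma\overline f&0\end{pmatrix},\qquad B^\star=[1]\,\overline B\,[1]^{-1}.$$
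The group $G=\{B:B^\star=B,\ \det B=1\}$ is $SU(2)$ if $\sigma=1$, and $SU(1,1)$ if $\sigma=-1$. An element of $G$ is determined real-linearly by either of its columns, and $|B^{-1}-I|=|B-I|$. For $z\in\mathbb C$ put
$$q=\frac v{\sqrt{2t}},\qquad\lambda=\frac{z-x}{4t},\qquad s=\frac{x-z}{\sqrt t},$$
and consider the system
\begin{equation}\label{lax}
\begin{aligned}
\Phi_x&=U\Phi,&U&=-i\lambda\sigma_3+[q],\\
\Phi_t&=V\Phi,&V&=2\lambda U+i\sigma_3[q_x]+\tfrac{i\sigma}{2t}(|v|^2-a^2)\sigma_3 .
\end{aligned}
\end{equation}
Using $\lambda_t=4\lambda\lambda_x$, one checks that $U_t-V_x+UV-VU=0$ is equivalent to \eqref{v}.

For $v=a$ the first equation is an equation in $s$ alone, equivalent to Weber's equation, and any function of $s$ that solves it also solves the second. It has a solution $\phi_0^-$ whose components are multiples of the parabolic cylinder functions $D_{i\nu}$ and $D_{i\nu-1}$, evaluated at $-e^{-i\pi/4}s/\sqrt2$. A second solution is $\phi_0^+(s)=(\sigma\overline{\phi^-_{0,2}},\overline{\phi^-_{0,1}})(-\overline s)$. By the classical expansions \cite[\S16.5]{WW}, the functions $\mu_0^\pm=e^{\pm is^2/8}\phi_0^\pm$ are bounded on $\Im s\le0$. They can be normalized so that, as $s\to\infty$ in this half-plane,
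$$\mu_0^-=(-s)^{i\nu}\big(e_1+O(1/s)\big)\ \text{ for }\Re s\le0,\qquad\mu_0^+=s^{-i\nu}\big(e_2+O(1/s)\big)\ \text{ for }\Re s\ge0 .$$
In particular $\det(\mu_0^-,\mu_0^+)=e^{-\pi\nu}$.

For general $v$ and $\Im z\ge0$ we define the Jost solutions by
$$\phi^\pm(x)=\phi_0^\pm(x)+\int_{\pm\infty}^x\mathcal U_0(x,y)\,[q-q_0]\,\phi^\pm(y)\,dy,$$
where $\mathcal U_0$ is the propagator in $x$ for $v=a$. We put $\mu^\pm=e^{\pm is^2/8}\phi^\pm$. Expressing $\mathcal U_0$ in the basis $\phi_0^\mp$ shows that the Volterra equation for $\mu^\pm$ has a bounded kernel, because $|e^{-i(s(x)^2-s(y)^2)/4}|=e^{-(x-y)\Im z/2t}$. So at each time $\mu^\pm$ is bounded and continuous for $\Im z\ge0$, and analytic in the interior.

For real $z$, let $\Phi^-,\Phi^+\in G$ have first column $\phi^-$ and second column $\phi^+$, respectively. Then
$$\Phi^\pm=(I+o(1))\,e^{i(s^2/8+\nu\log|s|)\sigma_3}\qquad\text{as }x\to\pm\infty .$$
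The matrix $(\partial_t-V)\Phi^\pm$ solves the first equation in \eqref{lax}. It tends to $0$ at $\pm\infty$ because $w$ is Schwartz, so it vanishes. Hence the transition matrix defined by
$$\Phi^-=\Phi^+M(z),\qquad M=\begin{pmatrix}\alpha&-\sigma\overline\beta\\ \beta&\overline\alpha\end{pmatrix},$$
\emph{does not depend on time}. Its entry $\alpha=\det(\mu^-,\mu^+)$ is bounded and analytic in the upper half-plane.

We record some elementary facts. The equation gives
\begin{equation}\label{mono}
\partial_x\big(|\mu_1^-|^2+\sigma|\mu^-_2|^2\big)=-4\sigma\,\Im\lambda\,|\mu_2^-|^2,
\end{equation}
and there is a similar identity for $\mu^+$. So if $\sigma=-1$, both $|\mu_1^-|^2-|\mu_2^-|^2$ and $|\mu_2^+|^2-|\mu_1^+|^2$ are at least $1$, with equality for real $z$. Put $\mathcal B(f,g)=f_1g_2+f_2g_1$. It follows that for $\sigma=-1$
\begin{equation}\label{herg}
|\alpha|\ge1\quad(\Im z\ge0),\qquad\Re\,\frac{\mathcal B(\mu^-,\mu^+)}\alpha=\frac{|\mu^-|^2+|\mu^+|^2}{2|\alpha|^2}\quad(z\in\R).
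\end{equation}

Next let $m^-=\mu_2^-/\mu_1^-$ and $m^+=\mu_1^+/\mu_2^+$. For large $\kappa=\Im z$ we have
\begin{equation}\label{ric}
m^-(x)=-\int_{-\infty}^xe^{2i\int_y^x\lambda}\big(\sigma\overline q+q\,(m^-)^2\big)dy,\qquad\partial_x\log\mu_1^-=q\,m^- .
\end{equation}
The kernel has modulus $e^{-\kappa(x-y)/2t}$. Therefore $\|m^-\|_{L^\infty}+\|m^--m_0^-\|_{L^1}=O(1/\kappa)$, and the same holds for $m^+$. At $z=x+i\kappa$ we obtain, as $\kappa\to\infty$,
\begin{equation}\label{large}
\frac{\mu_1^-}{\mu_{0,1}^-}\to1,\qquad\frac{\mu_2^+}{\mu_{0,2}^+}\to1,\qquad\kappa m^-\to-2t\sigma\overline q(x),\qquad\kappa m^+\to-2tq(x).
\end{equation}

\subsection{A normal form}
We work at $t=1$ and write
$$q=q^\circ+h,\qquad q^\circ=\int e^{ikx}d\nn(k),\qquad\sqrt2\,d\nn=a\,\delta_0+\hat w^\circ(1,k)\,dk .$$
Fix $z_0\in\R$, and let $z$ be real with $|z-z_0|\le1$. With $\varrho(s)=s/(1+s^2)$, put
$$\mathcal R(x,z)=\int e^{ikx}\varrho(x-z-2k)\,d\nn(k),\qquad R=2ie^{-is^2/4}\mathcal R,\qquad W(x)=\int\frac{d|\nn|(k)}{1+(x-z_0-2k)^2}.$$
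The weight $W$ is a function of $x-z_0$, and it is bounded in $L^1\cap L^\infty$. Differentiation and the Cauchy--Schwarz inequality give
$$|\mathcal R|^2+|\partial_z\mathcal R|+|R_x-q^\circ e^{-is^2/4}|\ls W.$$

The matrix $e^{-is^2\sigma_3/8}\Phi^-$ solves a system with coefficient $[qe^{-is^2/4}]$. We conjugate this system by $e^{[R]}$. We use the expansions
$$e^{-X}Ae^X=A+(AX-XA)+O(|A||X|^2),\qquad e^{-X}(e^X)_x=X_x+\tfrac12(X_xX-XX_x)+O(|X_x||X|^2),$$
and the identity $[f][R]-[R][f]=2i\sigma\Im(R\overline f)\sigma_3$. The new coefficient is
$$[he^{-is^2/4}]+2i\sigma\,\Re\big(\mathcal R(x,z_0)\,\overline{(q^\circ+2h)}\big)\sigma_3+\mathcal E+O(|h|W).$$
Here $\mathcal E=O(W)$ does not depend on $h$. The error made by replacing $z$ with $z_0$ in the diagonal term has been included in the last two terms.

To remove the diagonal term, define the real phase
$$\varphi(x)=\frac\nu2\log\big(1+(x-z_0)^2\big)+\int_{-\infty}^x\Big(2\sigma\Re\big(\mathcal R(y,z_0)\overline{(q^\circ+2h)}\big)-\nu\varrho(y-z_0)\Big)dy .$$
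The integrand is in $L^1$ because $w^\circ$ and $h$ are Schwartz. Let $\varphi_\infty$ be its integral over $\R$. Then $\Phi^-=e^{is^2\sigma_3/8}e^{[R]}e^{i\varphi\sigma_3}Y$, where
\begin{equation}\label{nf}
\begin{gathered}
Y_x=\Big([he^{-is^2/4-2i\varphi}]+e^{-i\varphi\sigma_3}\mathcal Ee^{i\varphi\sigma_3}+O(|h|W)\Big)Y,\\
Y(-\infty)=I,\qquad M=e^{i\varphi_\infty\sigma_3}Y(+\infty).
\end{gathered}
\end{equation}
The phases will be estimated by the following two bounds. In the first, $J$ is any interval; the second is H\"older's inequality.
\begin{equation}\label{logs}
\Big|\int_Je^{i\xi s}\varrho(s)\,ds\Big|\ls\omega(|\xi|),\qquad\sup_\xi\int\omega(|\xi-k|)^2\,|\hat w^\circ(1,k)|\,dk\ls\epsilon .
\end{equation}

\begin{lemma}\label{ref}
We have $|\Phi^{\circ\pm}(t,x,z)|\ls1$ for all $t\ge t_*$ and all real $x,z$. Moreover $|\alpha^\circ(z)|\approx1$ for $\Im z\ge0$.
\end{lemma}

\begin{proof}
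Take $h=0$ and $z_0=z$. By \eqref{nf} and Gronwall's inequality, $\Phi^{\circ-}$ and $M^\circ$ are bounded at $t=1$, and hence so is $\Phi^{\circ+}$. This bound depends only on the total variation of $\nn$. In the variable $s$, the system at time $t$ is the system at time $1$ with a dilated potential, and dilations preserve the norm of $\A$. So the first assertion follows from Proposition \ref{small}.

We now compare with $v=a$. Passing from $\nn_0$ to $\nn$ changes $R$ by $O(\epsilon)$ in $L^2\cap L^\infty$, and $R_x-q^\circ e^{-is^2/4}$ by $O(\epsilon)$ in $L^1$. It changes $q^\circ$ by $O(\epsilon)$ in $L^\infty$. Hence $\|\mathcal E-\mathcal E_0\|_{L^1}\ls\epsilon$. By \eqref{logs},
$$\sup_x|\varphi^\circ-\varphi_0|\ls\iint\omega(|k-k'|)\,d\big|\nn\otimes\overline\nn-\nn_0\otimes\nn_0\big|\ls\epsilon .$$
Therefore $|\alpha^\circ-e^{-\pi\nu}|\ls\epsilon$ on $\R$. The maximum principle extends this bound to the upper half-plane.
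\end{proof}

\subsection{From the data to the transition matrix}
The first term in \eqref{nf} is a standard Zakharov--Shabat potential. We need the following estimate for it.

\begin{lemma}\label{planch}
Let $g\in L^1\cap L^2$ with $\|g\|_{L^2}\le B$, and let $K(x,\xi)$ solve $K_x=[ge^{i\xi x}]K$, $K(-\infty)=I$. Put $\Gamma=\|g\|_{H^{-1}}$ and $\chi=e^{-|\cdot|}*|g|$. There is a set $E\subset[-1,1]$ with $|E|\le C(B)\Gamma^2$, such that $|K(+\infty,\xi)|\ls1$ on $[-1,1]\setminus E$, and
$$\int_{[-1,1]\setminus E}|K(x,\xi)-I|^2d\xi\le C(B)\big(\Gamma^2+\chi(x)^2\big),\qquad-\infty<x\le+\infty .$$
\end{lemma}

\begin{proof}
In this proof $\mu^\pm,m^\pm,\alpha$ refer to the first system in \eqref{lax} with $q=g$ and constant $\lambda=\xi/2$, normalized by $\mu^-(-\infty)=e_1$ and $\mu^+(+\infty)=e_2$. Thus $\mu^-=(K_{11},e^{i\xi x}K_{21})$. The functions $\mu^\pm$ are bounded and analytic for $\Im\xi>0$, and \eqref{mono}--\eqref{ric} hold for them. Constants depend on $B$.

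Take $\xi=i\kappa$ with $\kappa=1+8B^2$, and let $k(x)=e^{-\kappa x}1_{x>0}$. Then $m^-=-k*(\sigma\overline g+g(m^-)^2)$. Since $B\|k\|_{L^2}\le\frac14$, we get
$$|m^-|\le2k*|g|\le\min(\tfrac12,2\chi),\qquad\|m^-\|_{L^2}\le2\|k*\overline g\|_{L^2}\ls\Gamma .$$
Hence $\log\mu_1^-=\int_{-\infty}^xgm^-=O(\Gamma)$. Its real part is smaller. Indeed, by \eqref{mono},
$$\log\big(|\mu_1^-|^2(1+\sigma|m^-|^2)\big)=-2\sigma\kappa\int_{-\infty}^x\frac{|m^-|^2}{1+\sigma|m^-|^2}=O(\Gamma^2).$$
The same argument applies to $\mu^+$. So at $\xi=i\kappa$
\begin{equation}\label{quad}
|m^\pm|^2+\big|\Re\big(1-(\mu_1^-)^{\pm1}\big)\big|+\big|\Re\big(1-(\mu_2^+)^{\pm1}\big)\big|\ls\Gamma^2+\chi(x)^2 .
\end{equation}

If $\sigma=1$, then $|\mu^--e_1|^2=2\Re(1-\mu_1^-)$ on $\R$. The Poisson formula at $i\kappa$ and \eqref{quad} give the result, with $E$ empty.

If $\sigma=-1$, let $\mathcal F$ be the matrix with columns $\mu^-/\alpha$ and $\mu^+/\alpha$. By \eqref{herg}, on $\R$,
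$$|\mathcal F-I|^2=2\Re\Big(\frac{\mathcal B(\mu^-,\mu^+)}\alpha+1-\frac{\mu_1^-+\mu_2^+}\alpha\Big),\qquad\Big|1-\frac1\alpha\Big|^2\le2\Re\Big(1-\frac1\alpha\Big).$$
We have $\alpha=\mu_1^-\mu_2^+(1-m^-m^+)$, and also $\alpha=\mu_1^-(+\infty)$. So by \eqref{quad} the Poisson integrals at $i\kappa$ of the two left-hand sides are $O(\Gamma^2+\chi^2)$ and $O(\Gamma^2)$, respectively. Take $E=\{\xi\in[-1,1]:|\alpha|>2\}$. Then $|E|\ls\Gamma^2$, and outside $E$ we have $|\mu^--e_1|\ls|\mathcal F-I|+|1-1/\alpha|$.

In both cases the estimate at $x=+\infty$ follows by passing to the limit.
\end{proof}

We measure the perturbation, and its effect on the transition matrix, by
$$\|h\|_{\log}=\|\omega(|\xi|)\hat h\|_{L^2},\qquad\delta(z)=\min\big(1,|M(z)-M^\circ(z)|\big).$$

\begin{prop}\label{direct}
If $h=q(1)-q^\circ(1)$ satisfies $\|h\|_{\log}\le B$, then $\|\delta\|_{L^2}\le C(B)\|h\|_{\log}$.
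\end{prop}

\begin{proof}
Fix $z_0$, and put $g=he^{-i(x-z_0)^2/4-2i\varphi}$ and $\xi=(z-z_0)/2$. Then $he^{-is^2/4-2i\varphi}$ equals $ge^{i\xi x}$ times a unimodular factor that does not depend on $x$. Let $K$ solve \eqref{nf} with only the first coefficient retained. Up to conjugation by a constant diagonal unitary matrix, $K$ is the matrix of Lemma \ref{planch}. Note that $\chi=e^{-|\cdot|}*|h|$ does not depend on $z_0$.

We need two estimates in $L^2(dz_0)$. The first is
\begin{equation}\label{Gam}
\int\Gamma(z_0)^2dz_0\ls\|h\|_{L^2}^2 .
\end{equation}
To prove it, let $l=(1+\partial_x)^{-1}(he^{-i(x-z_0)^2/4})$. By Plancherel's theorem, $\int\|l\|_{L^2}^2dz_0=C\|h\|_{L^2}^2$. We have
$$g=\partial_x(le^{-2i\varphi})+(1+2i\varphi')\,le^{-2i\varphi},\qquad|\varphi'|\ls1+|h| .$$
Since $L^1+L^2\subset H^{-1}$, this gives $\Gamma\ls\|l\|_{L^2}$, and \eqref{Gam} follows.

The second estimate is
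\begin{equation}\label{phase}
\sup_{-\infty<y\le+\infty}\int\big|(\varphi-\varphi^\circ)(z_0+y)\big|^2dz_0\ls\|h\|_{\log}^2 .
\end{equation}
Indeed,
$$(\varphi-\varphi^\circ)(z_0+y)=4\sigma\Re\int\!\!\int_{-\infty}^y(e^{ik\cdot}\,\overline h)(z_0+y')\,\varrho(y'-2k)\,dy'\,d\nn(k).$$
By the first bound in \eqref{logs}, its norm in $L^2(dz_0)$ is at most $C\int\|\omega(|\cdot-k|)\hat h\|_{L^2}\,d|\nn|(k)$. The Dirac mass in $\nn$ contributes $C\|h\|_{\log}$. The rest contributes $C\|h\|_{L^2}$, by the Cauchy--Schwarz inequality in $k$ and the second bound in \eqref{logs}.

Now $K^{-1}Y$ and $Y^\circ$ solve linear systems with the same value at $-\infty$. The coefficient of the second is $O(W)$, and the two coefficients differ by at most
$$C\big(|K-I|+|\varphi-\varphi^\circ|+|h|\big)W+C|K-I|^2(1+|h|)W.$$
Let $D$ be the integral in $x$ of this expression. If $D\le1$, Gronwall's inequality gives $|K^{-1}Y-Y^\circ|\ls D$. So for $\xi\notin E$, and any value of $D$,
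$$\delta(z)\ls\min(1,D)+|K(+\infty)-I|+|\varphi_\infty-\varphi_\infty^\circ| .$$
We apply the Cauchy--Schwarz inequality to the linear terms in $D$, and $\min(1,\cdot)^2\le|\cdot|$ to the quadratic one. This gives
$$\min(1,D)^2\ls\int\Big(|K-I|^2(1+|h|)+|\varphi-\varphi^\circ|^2+|h|^2\Big)W\,dx .$$
We integrate over $|z-z_0|\le1$, using Lemma \ref{planch}, the bound $\delta\le1$ on $E$, and $\int(1+|h|)W\ls1$. We obtain
$$\int_{|z-z_0|\le1}\delta^2dz\ls\Gamma(z_0)^2+|\varphi_\infty-\varphi_\infty^\circ|^2+\int\Big(\chi^2(1+|h|)+|\varphi-\varphi^\circ|^2+|h|^2\Big)W\,dx .$$
Finally we integrate in $z_0$. The result follows from \eqref{Gam}, \eqref{phase} and $\|\chi\|_{L^2\cap L^\infty}\ls\|h\|_{L^2}$.
\end{proof}

\subsection{From the transition matrix to the solution}
For a compactly supported matrix function $\Delta\in L^2(\R)$, put
$$y_\Delta(t,x)=\frac i{\sqrt t}\int\big(\Phi^{\circ+}\Delta(z)(\Phi^{\circ+})^{-1}\big)_{12}\,dz .$$

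\begin{lemma}\label{sq}
For $T\ge t_*$ we have $\|y_\Delta\|_{L^4(I_T,L^\infty)}\ls T^{\frac14-\theta}\ell(T)\|\Delta\|_{L^2}$.
\end{lemma}

\begin{proof}
We omit the superscript $\circ$. The map $\Delta\mapsto y_\Delta$ is complex linear and vanishes on scalar matrices. So we may assume that $\Delta^\star=\Delta$ and $\operatorname{tr}\Delta=0$. Then $\Phi^+\Delta(\Phi^+)^{-1}=e\sigma_3+[f]$ for some scalar functions $e,f$. By \eqref{lax},
$$f_x=-2i\lambda f-2qe,\qquad e_x=\sigma(\overline qf-q\overline f),\qquad f_t=2\lambda f_x-2iq_xe+\frac{i\sigma}t(|v|^2-a^2)f .$$
Eliminating $e$, we find that $if/\sqrt t$ solves \eqref{linearized}. By Lemma \ref{ref}, $y_\Delta$ is therefore a bounded solution of \eqref{linearized}.

At $t=1$, the derivative $\dot M$ of the transition matrix in a Schwartz direction $h$ satisfies
$$\dot MM^{-1}=\int(\Phi^+)^{-1}[h]\,\Phi^+dx .$$
By Proposition \ref{direct} and Fatou's lemma, the $L^2$ norm of this function of $z$ is $O(\|h\|_{\log})$. We multiply by $\Delta$, take the trace and integrate in $z$. Since $\operatorname{tr}([h][f])=-2\sigma\Re(\overline hf)$, we get
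$$\Big|\Im\int\overline h\,y_\Delta(1)\,dx\Big|\ls\|\Delta\|_{L^2}\|h\|_{\log}.$$
By duality, $\|\hat y_\Delta(1)/\omega(|\xi|)\|_{L^2}\ls\|\Delta\|_{L^2}$. As $p<2$, this implies $\|y_\Delta(1)\|_{\X^p}\ls\|\Delta\|_{L^2}$.

It remains to identify $y_\Delta$ with the solution given by Proposition \ref{small} for this datum. Their difference $y$ lies in $L^1_{\rm loc}L^\infty$ and vanishes at $t=1$. The quantity $\Im\int\overline y\,\tilde y\,dx$ is constant in time for every Schwartz solution $\tilde y$ of \eqref{linearized}, and such solutions can be prescribed at any time. So $y=0$. Proposition \ref{small} and Lemma \ref{multi} now give the estimate.
\end{proof}

\begin{prop}\label{inverse}
Let $w$ be a Schwartz solution on an interval $\mathcal I\subset[t_*,\infty)$ containing $1$, with $\delta\in L^2$. Then for $T\ge t_*$
$$\|w-w^\circ\|_{L^4(\mathcal I\cap I_T,L^\infty)}\ls T^{\frac14-\theta}\ell(T)\|\delta\|_{L^2}+T^{-\frac14}\|\delta\|_{L^2}^2 .$$
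\end{prop}

\begin{proof}
\emph{Step 1: the jump.} Fix $(t,x)$. Let $\mathfrak t=1$ if $\sigma=1$, and $\mathfrak t=\alpha^\circ/\alpha$ if $\sigma=-1$. For $\Im z\ge0$ define
$$N(z)=\mathfrak t\,\big(\mu^-/\alpha^\circ,\ \mu^+\big)\big(\mu^{\circ-}/\alpha^\circ,\ \mu^{\circ+}\big)^{-1}.$$
The matrix that is inverted has determinant one. By Lemma \ref{ref} and \eqref{herg}, $N$ is bounded and analytic, with a bound that for the moment depends on $w(t)$. We extend it to the lower half-plane by $N(\overline z)=N(z)^\star$. From \eqref{large} we get, as $\kappa\to\infty$,
\begin{equation}\label{recon}
N(x+i\kappa)\to I,\qquad\kappa N_{12}(x+i\kappa)\to-\sqrt{2t}\,(w-w^\circ)(t,x).
\end{equation}
On the real line, $\Phi^-=\Phi^+M$ gives the boundary value from above as
$$N=\Phi^+\Lambda(\Phi^{\circ+})^{-1},\qquad\Lambda=\mathfrak t\begin{pmatrix}\alpha/\alpha^\circ&0\\(\beta-\beta^\circ)/\alpha^\circ&1\end{pmatrix}.$$
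For both signs, $|\Lambda-I|\ls\delta$.

Let $\mathcal O=\{\delta\le c_0\}$, where $c_0$ is so small that $|\Lambda-I|\le\frac12$ on $\mathcal O$. Put $\Delta=I-\Lambda^{-1}\Lambda^\star$ on $\mathcal O$, and $\Delta=0$ elsewhere. Then $|\Delta|\ls\delta$, and $\Delta$ does not depend on $(t,x)$. The jump $j=N-N^\star$ equals $N\Phi^{\circ+}\Delta(\Phi^{\circ+})^{-1}$ on $\mathcal O$, and $|j|\le2|N-I|$ everywhere. Hence, uniformly in $(t,x)$,
\begin{equation}\label{jump}
j=\Phi^{\circ+}\Delta(\Phi^{\circ+})^{-1}+O(\delta\,|N-I|).
\end{equation}
In particular $j\in L^2$. The difference between $N$ and the Cauchy integral of $j$ is entire and bounded. So by \eqref{recon}
\begin{equation}\label{cauchy}
N(\zeta)=I+\frac1{2\pi i}\int\frac{j(z)}{z-\zeta}\,dz,
\end{equation}
and $N-I$ belongs to the Hardy space $\mathcal H^2$ of the upper half-plane.

\emph{Step 2: a uniform bound.} We claim that, uniformly in $(t,x)$,
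\begin{equation}\label{NL2}
\|N-I\|_{L^2(\R)}\ls\|\delta\|_{L^2}.
\end{equation}
If $\sigma=1$, then $\Phi^+$ is unitary, so $|N|\ls1$ on $\R$. Thus $|j|\ls\delta$, and \eqref{NL2} follows from \eqref{cauchy}.

Let $\sigma=-1$. Then $\mathfrak t=\det N\in1+\mathcal H^2$, and $1/\mathfrak t$ is bounded. Hence $\mu^\pm-\mu^{\circ\pm}\in\mathcal H^2$. The function
$$H=\frac1\alpha\,\mathcal B\big(\mu^--\mu^{\circ-},\ \mu^+-\mu^{\circ+}\big)$$
is therefore in $\mathcal H^1$, and its integral over $\R$ is zero. So it suffices to prove that, for some $c>0$,
\begin{equation}\label{coer}
\Re H\ge c\,|N-I|^2-C\delta^2\quad\text{on }\R .
\end{equation}
By Lemma \ref{ref}, $|N|\approx(|\mu^-|+|\mu^+|)/|\alpha|$ on $\R$. Expanding $H$ and using \eqref{herg} gives $\Re H\ge c|N|^2-C|N|-C$. This proves \eqref{coer} outside $\mathcal O$.

On $\mathcal O$ the coefficient $\alpha$ is bounded, so $|\beta/\alpha|\le1-c$. Put $d^\pm=\phi^\pm-\phi^{\circ\pm}$. Then $H=\mathcal B(d^-,d^+)/\alpha$, and the relation $\Phi^-=\Phi^+M$ gives
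$$d^-=\alpha\,\big(\overline{d_2^+},\overline{d_1^+}\big)+\beta d^++O(\delta).$$
Therefore $\Re H\ge(1-|\beta/\alpha|)|d^+|^2-C\delta|d^+|$. Since $|N-I|\ls|d^+|+\delta$ on $\mathcal O$, we obtain \eqref{coer} there as well.

\emph{Step 3: reconstruction.} By \eqref{recon} and \eqref{cauchy},
$$(w-w^\circ)(t,x)=-\frac1{2\pi\sqrt{2t}}\lim_{\kappa\to\infty}\int\frac\kappa{\kappa+i(z-x)}\,j_{12}(z)\,dz .$$
By \eqref{NL2}, the error term in \eqref{jump} contributes $O(t^{-1/2}\|\delta\|_{L^2}^2)$. For the main term we use
$$\frac\kappa{\kappa+i(z-x)}=\int_0^\infty e^{-\eta}e^{-i\eta(z-x)/\kappa}d\eta .$$
Its contribution is then at most
$$C\liminf_{\kappa\to\infty}\liminf_{n\to\infty}\int_0^\infty e^{-\eta}\,\big|y_{\Delta_{n,\eta/\kappa}}(t,x)\big|\,d\eta,\qquad\Delta_{n,b}=1_{|z|\le n}e^{-ibz}\Delta .$$
All the functions $\Delta_{n,b}$ have $L^2$ norm $O(\|\delta\|_{L^2})$. We conclude by Lemma \ref{sq}, Minkowski's inequality and Fatou's lemma.
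\end{proof}

\section{Scattering for the nonlinear equation}\label{s-scat}

From now on constants may depend on the datum.

\subsection{Global existence}

\begin{prop}\label{global}
Let $1<p\le2$ and $w(1)\in\X^p$. The solution exists on $(0,\infty)$, and $\|w\|_{Z^p(I_T)}\ls\ell(T)$ for $T\ge1$.
\end{prop}

\begin{proof}
Suppose first that $p<2$, and fix $t_*$. Let $\hat w^\circ(1)$ be the restriction of $\hat w(1)$ to the set
$$\{|\xi|<1/n\}\cup\{|\hat w(1,\xi)|>n\}.$$
The measure of this set tends to zero, so $\|\hat w^\circ(1)\|_{L^1\cap L^p}\le\epsilon/2$ for large $n$. The Fourier transform of $w(1)-w^\circ(1)$ is bounded, lies in $L^p+L^2$, and vanishes near the origin. So this difference has finite norm $\|\cdot\|_{\log}$.

We approximate the two pieces by Schwartz functions in these two norms. By the local theory, it suffices to prove bounds for the approximate solutions that are uniform in the approximation. We again call these solutions $w$ and $w^\circ$.

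Propositions \ref{small}, \ref{direct} and \ref{inverse} give
\begin{equation}\label{decay}
\|w\|_{L^4(I_T,L^\infty)}+\|w^\circ\|_{L^4(I_T,L^\infty)}\ls T^{\frac14-\theta}\ell(T),\qquad T\ge t_*,
\end{equation}
at first on the interval of existence of $w$. By the continuation criterion, $w$ exists on $[t_*,\infty)$.

We have $|F(w)-F(w^\circ)|\le\mathcal V(t)\,|w-w^\circ|$, where $\mathcal V$ is a constant times the sum of the $L^\infty$ norms of $w$ and $w^\circ$ and of their squares. By \eqref{decay}, $\int_{t_*}^\infty\mathcal V(\tau)\ell(\tau)\,d\tau/\tau\ls1$. For $t\ge1$, Lemma \ref{lin} and \eqref{duh} give
$$\frac{\|(w-w^\circ)(t)\|_{L^2}}{\ell(t)}\ls1+\int_1^t\mathcal V(\tau)\ell(\tau)\,\frac{\|(w-w^\circ)(\tau)\|_{L^2}}{\ell(\tau)}\,\frac{d\tau}\tau .$$
A similar inequality holds on $[t_*,1]$. By Gronwall's inequality and Proposition \ref{small}, $\|w(t)\|_{\X^p}\ls\ell(t)$ on $[t_*,\infty)$. We pass to the limit and apply \eqref{upgrade}. Since $t_*$ is arbitrary, the solution exists on $(0,\infty)$.

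If $p=2$, we first apply the result with exponent $3/2$. This gives a global solution that satisfies \eqref{decay} with $\theta=1/6$. The same Gronwall argument, with $w^\circ=0$, shows that the local $L^2$ solution is global and that $\|w(t)\|_{L^2}\ls\ell(t)$. We conclude again by \eqref{upgrade}.
\end{proof}

\subsection{Asymptotic completeness}
We prove Theorem \ref{main}, apart from bijectivity. We write $F=F(w(\tau))$, and claim that for $T\ge1$
\begin{equation}\label{Flog}
\int_{I_T}\big\|\omega(\tau\xi^2)\hat F\big\|_{L^p+L^2}\frac{d\tau}\tau\ls T^{-\theta}\ell(T)^2 .
\end{equation}
Without the weight, this is \eqref{Fest} combined with Proposition \ref{global}. The weight matters only on $\tau\xi^2\le1$. By Young's inequality, the Fourier transform of a product of two elements of $\X^p$ is in $L^{\tilde p}(-1,1)$, with $1/\tilde p=2/p-1$. H\"older's inequality then gives
$$\|\omega(\tau\xi^2)\hat F\|_{L^p(\tau\xi^2\le1)}\ls\tau^{-\theta}\|w\|_{\X^p}\big(\|w\|_{\X^p}+\||w|^2\|_{\X^p}\big).$$
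The last term is controlled by Lemma \ref{multi}, and \eqref{Flog} follows.

By Lemma \ref{lin} and \eqref{Flog}, the integral in
\begin{equation}\label{g}
g=w(1)-\int_1^\infty S(1,\tau)\,iF\,\frac{d\tau}\tau
\end{equation}
converges in $\X^p$, and
\begin{equation}\label{back}
w(t)=S(t,1)g+\int_t^\infty S(t,\tau)\,iF\,\frac{d\tau}\tau .
\end{equation}
The last integral has norm at most $C\sum_{T\ge t/2}\ell(T/t)T^{-\theta}\ell(T)^2\ls t^{-\theta}\ell(t)^2$. This is the estimate in (i). If $S(t,1)g'\to0$ in $\X^p$, then $\Omega g'=0$ by \eqref{holder}, so $g'=0$. Hence $g$ is unique.

The estimate in (ii) follows from (i) and \eqref{holder}, with $f_+=\Omega g$.

We turn to (iii). Since $\omega(\xi^2)\le\ell(\tau)\omega(\tau\xi^2)$, we deduce from \eqref{Flog} and \eqref{g} that $\omega(\xi^2)(g-w(1))^\sharp\in L^p+L^2$. So \eqref{logcond} is equivalent to $g_1^\flat\in L^p+L^2$. By the first relation in \eqref{linrate}, this is equivalent to $f_+\in\X^p$, which is necessary for convergence in $\X^p$. Conversely, if $g^\flat_1\in L^p+L^2$, the second relation in \eqref{linrate} and dominated convergence give $\Pi(t)S(t,1)g\to f_+$ in $\X^p$. Together with (i), this proves (iii).\qed

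\subsection{Regularity of the asymptotic state}
We prove Corollary \ref{cor}. Condition \eqref{logcond} holds with $p=2$. So $w$ is bounded in $L^2$ for $t\ge1$, and hence in $Z^2(I_T)$ uniformly in $T\ge1$. By Lemma \ref{multi},
\begin{equation}\label{F2}
\int_{I_T}\big(\|F\|_{L^2}+\|w\|_{L^3}^3\big)\frac{d\tau}\tau\ls T^{-\frac14},\qquad\int_{I_T}\|\hat F\|_{L^\infty}\frac{d\tau}\tau\ls1 .
\end{equation}
We have $f_+=\Omega w(1)-\int_1^\infty\Omega_\tau iF\,d\tau/\tau$, and therefore
$$\Pi(t)w(t)-f_+=\big(\Pi(t)S(t,1)-\Omega\big)w(1)-\int_1^t\big(\Pi(t)S(t,\tau)-\Omega_\tau\big)iF\,\frac{d\tau}\tau+\int_t^\infty\Omega_\tau iF\,\frac{d\tau}\tau .$$
We estimate the three terms in $L^2$ by \eqref{linrate} and \eqref{F2}. The first is $O(t^{\gamma-1/4}\ell(t))$. The second is $O(t^{-1/4}\ell(t)^2)$, because $\|\omega(\tau\xi^2)/(1+t\xi^2)\|_{L^2}\ls t^{-1/4}\ell(t)$. The third is $O(t^{-1/4})$, because $\|\Omega_\tau iF\|_{L^2}\ls\|F\|_{L^2}+\tau^{-1/4}\|\hat F\|_{L^\infty}$. This gives the rate.

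Now let $|\xi|\le1$. The term $\Omega w(1)$ contributes $O(|\xi|^{-2\gamma}\ell(|\xi|))$ to $\hat f_+(\xi)$, and the times $\tau\le\xi^{-2}$ contribute $O(\ell(|\xi|)^2)$. It remains to bound the integrals over $J=[\xi^{-2},t_1]$, uniformly in $t_1$.

Up to errors $O(1)$, we can make three simplifications. By \eqref{linrate} with $t=\tau$, we can replace $\Omega_\tau$ by $\Pi(\tau)$. By \eqref{F2}, we can drop the cubic term. By the rate just proved, we can replace $w$ by $\Pi(\tau)^{-1}f_+$ in the quadratic terms. What is left is bounded by a sum of terms
$$C\int|\hat f_+(\xi-\eta)|\,|\hat f_+(\pm\eta)|\,\Big|\int_Je^{i\tau\Theta(\xi,\eta)}\tau^{-1\pm i\nu}d\tau\Big|\,d\eta$$
with real phases $\Theta$.

The inner integral is bounded uniformly in $\Theta$ and $J$. Indeed, for $\tau|\Theta|\le1$ we replace the exponential by $1$ and use $\nu\ne0$, and for $\tau|\Theta|\ge1$ we integrate by parts. So these terms are $O(\|f_+\|_{L^2}^2)$, and the corollary follows.\qed

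\appendix

\section{Wave operators}\label{a-wave}

We prove the two bijectivity statements in Theorem \ref{main}. Given $g\in\X^p$, consider \eqref{back} as a fixed point problem on $[T_0,\infty)$, for the norm
$$\sup_{T\ge T_0}\|w\|_{Z^p(I_T)}/\ell(T).$$
By Lemma \ref{lin}, $S(t,1)g$ has norm at most $C\|g\|_{\X^p}$. By Lemmas \ref{lin} and \ref{multi}, on a ball of radius $B$ the norm and the Lipschitz constant of the integral term are at most $C(B)T_0^{-\theta}\ell(T_0)$. So for $B>2C\|g\|_{\X^p}$ and $T_0$ large there is a unique fixed point in this ball. It solves \eqref{w} and satisfies the estimate in (i) for large $t$.

The scaling $w(Lt,\sqrt Lx)$ preserves both \eqref{w} and the space $\X^p$. So by Proposition \ref{global} the fixed point extends to $(0,\infty)$. This proves that $w(1)\mapsto g$ is onto.

Two solutions with the same $g$ both satisfy \eqref{back}, and by Proposition \ref{global} they lie in a common ball. They therefore coincide for large times, and hence for all times. This proves injectivity.

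Formula \eqref{g} does not depend on $p$, and by \eqref{holder} the multiplier $\Omega$ is a bijection of $\bigcup_{1<p\le2}\X^p$. So $u(1)\mapsto f_+=\Omega g$ is a bijection of this union.\qed

\section{Failure of scattering at the endpoint}\label{a-fail}

We prove Theorem \ref{fail}. For real $c$, the function
$$P(t,c)=(a+c)\,e^{i\sigma(2ac+c^2)\log t}$$
is a solution of \eqref{v} that does not depend on $x$. For every $c>0$ it takes the value $-(a+c)$ at arbitrarily large times. We shall insert such solutions on longer and longer intervals.

Fix a real Schwartz function $\zeta$ with $\zeta(0)=1$ and $\hat\zeta$ supported in $[-1,1]$. We construct by induction Schwartz solutions $w_j$ and times $t_j$, starting from $w_0=0$ and $t_0=1$. The data are
$$w_{j+1}(1,x)=w_j(1,x)+c_j\,\zeta\Big(\frac{x-x_j}{L_j}\Big),\qquad c_j>0,\quad L_j\ge1 .$$
These solutions are global by Theorem \ref{main}. For the added term, the norm $\|\hat f\|_{L^1}+\|\xi\hat f\|_{L^\infty}$ is a fixed multiple of $c_j$, whatever $x_j$ and $L_j$ are.

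We first choose $c_j$ so small that this norm is less than $2^{-j-1}\epsilon$, and that
\begin{equation}\label{cauchyj}
\|w_{j+1}-w_j\|_{Z^1([1,t_j])}\le2^{-j}c_*
\end{equation}
for all $x_j$ and $L_j$. Here $c_*$ is a small constant depending only on $a$. This choice is possible by the local theory in $\X^1$. Next we choose $t_{j+1}>t_j+1$ with $P(t_{j+1},c_j)=-(a+c_j)$, and we put
$$b(t,x)=P\big(t,c_j\zeta((x-x_j)/L_j)\big)-a .$$
On $[1,t_{j+1}]$ the function $w_j+b$ is bounded, uniformly in $x_j$ and $L_j$. It has the same datum as $w_{j+1}$, and it solves \eqref{w} up to an error $b_{xx}+O(|w_j||b|)$.

This error is as small as we wish in $L^\infty L^2$, if we take $L_j$ large and then $x_j$ large. By the Strichartz estimates and a continuity argument, $w_{j+1}-w_j-b$ is then as small as we wish in $L^\infty([1,t_{j+1}],L^2)$. Now $|b(t_{j+1})|\ge7a/4$ on an interval around $x_j$ of length proportional to $L_j$. So we can arrange that $|w_{j+1}(t_{j+1})|\ge3a/2$ on a set of measure at least $j+2$.

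By \eqref{cauchyj}, the $w_j$ converge in $Z^1$ on every compact interval of $[1,\infty)$. The limit $w$ is a global solution, and its datum has the required support and size. Moreover $\|w(t_j)-w_j(t_j)\|_{\X^1}\le2c_*$. If $c_*$ is small enough, it follows that $|w(t_j)|\ge a$ on a set of measure at least $j$.

Finally, suppose that $e^{-it\partial_x^2}u(t)$ converged in $\X^1$. Its limit would be the sum of a function of norm less than $a/4$ in $\A$ and a function in $L^2$. For large $t$, $w(t)$ would then be the sum of a function of modulus less than $a/2$ and a function bounded in $L^2$. The measure of $\{|w(t)|\ge a\}$ would stay bounded, which is a contradiction.\qed

\end{document}
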